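\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\TT}{\mathbf T}
\renewcommand{\AA}{\mathbf A}
\renewcommand{\O}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\epsbar}{\overline{\epsilon}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
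\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ob}{Ob}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Lifting Ordinary Torsion Classes of Bianchi Groups to Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cohomology of a Bianchi group contains mod $p$ eigenclasses that do not come from automorphic forms. It is expected that they come from $p$-adic automorphic forms of characteristic zero. We prove this for ordinary classes with large Galois image at a split prime $p\geq 11$, after adding a single prime $q$ to the level. In fact, for a positive density of $q$ the whole $q$-new part of Hida's nearly ordinary homology is non-zero and $p$-torsion free. The main step shows that one prime with Ramakrishna's deformation condition removes all excess components from the special fiber of the deformation space, however singular the local deformation rings are.
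\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Deligne--Serre lemma, a non-Eisenstein system of Hecke eigenvalues in the mod $p$ cohomology of a modular curve is the reduction of the eigenvalues of a modular form. Over an imaginary quadratic field $F$ this fails, because the integral homology of Bianchi groups has a great deal of torsion. The torsion classes still have Galois representations, by work of Scholze \cite{Sch}, so it is natural to look for characteristic zero objects on $\GL_2$ over $F$ that reduce to them.

Hida theory provides candidates. Suppose that $p$ splits in $F$, and let $\m$ be an ordinary mod $p$ system of Hecke eigenvalues of tame level $K$. The nearly ordinary homology of the tower of $p$-power levels, localized at $\m$, is a non-zero module $M$ over an Iwasawa algebra $\Lambda$, and its support has codimension one \cite{Hid}. Following Calegari and Mazur \cite[\S1.1]{CM}, a nearly ordinary \emph{$p$-adic automorphic form} is a characteristic zero point of the Hecke algebra of $M$. The difficulty is that the locus $p=0$ also has codimension one. When $\m$ has no classical lift, Hida theory does not rule out that $M$ is killed by a power of $p$ at every tame level, in which case no such form would lift $\m$.

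We show that this does not happen. Write $\rhobar$ for the Galois representation attached to $\m$. Here is a short form of our result; Theorem~\ref{thm:precise} is the full statement.

\begin{thm}\label{thm:main}
Let $F$ be an imaginary quadratic field and $p\geq 11$ a prime that splits in $F$. Let $\m$ be an ordinary mod $p$ system of Hecke eigenvalues for $\GL_2$ over $F$ of neat tame level $K$, and suppose that the image of $\rhobar$ contains $\SL_2(\FF_p)$. Then for a set of primes $q$ of $F$ of positive density, the $q$-new quotient of the nearly ordinary homology of tame level $K_0(q)$, localized at $\m$, is non-zero and has no $p$-torsion. In particular, $\m$ lifts to a family of characteristic zero $p$-adic automorphic forms of tame level $K_0(q)$.
\end{thm}

The family has dimension three, and two of these dimensions come from twisting. There is no hypothesis on $\rhobar$ at the places where it ramifies, and it need not be distinguished at $p$. The full statement also lifts cohomology classes and not just their eigenvalues: any ordinary class modulo $p^n$ belonging to $\m$ becomes, after stabilization at a suitable $q$, the reduction of a characteristic zero class.

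We first describe the earlier work on this problem, and then outline the argument.

\subsection{Torsion Classes and Their Lifts}

Calegari and Emerton conjecture that the first completed homology of a Bianchi group has no $p$-torsion \cite{CE}. This would imply that every non-Eisenstein torsion eigensystem lifts to a characteristic zero eigensystem in completed cohomology. Theorem~\ref{thm:main} proves this consequence for the eigensystems considered here, at the cost of one prime in the level (see Remark~\ref{rmk:completed}).

One can also look for classical lifts at higher level. Calegari and Venkatesh proved a level raising theorem for torsion classes \cite[\S4.3]{CV}. They observed that it often produces classical lifts in examples, but the new class it guarantees may again be torsion. Combes and Damm-Johnsen \cite{CD} study such lifts further, and use Galois-theoretic methods to produce some when $p\leq 5$ and the eigenvalues lie in $\FF_p$.

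More is known for Galois representations. Calegari and Mazur applied the method of Ramakrishna \cite{Ram} to lift $\rhobar$ to a one-parameter family of nearly ordinary representations in characteristic zero \cite[Theorem 1.5]{CM}. They impose conditions at $p$, assume that the local deformation problems at the other ramified places are unobstructed, and allow a set of auxiliary primes. Fakhruddin, Khare and Patrikis \cite{FKP} later showed how to run Ramakrishna's method with singular local conditions. Neither paper shows that these non-geometric lifts occur in cohomology. That would follow from an $R=\TT$ theorem at the auxiliary level, of the kind studied in \cite{CG} and \cite{KT}. We do not prove or use such a theorem over $F$. Our argument is closer to that of Khare \cite{Kha}, who compared deformation rings with Hecke algebras over $\QQ$ by raising the level at Ramakrishna's primes.

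\begin{remark}
We do not prove that $M$ is $p$-torsion free at the original level, and we say nothing about non-ordinary classes. The bound $p\geq 11$ comes from applying an automorphy lifting theorem in dimension four.
\end{remark}

\subsection{Overview of the Proof}

The topological part of the argument is in \S\ref{sec:level}. Ihara's lemma shows that the $q$-new module is non-zero and has projective dimension one over $\Lambda$. If it had $p$-torsion, it would therefore be supported on the whole special fiber of $\Spec\Lambda$. After removing twists, this would give a two-dimensional family of Galois representations in characteristic $p$ satisfying Ramakrishna's condition at $q$. So it suffices to choose $q$ for which the mod $p$ deformation ring $R_q$ has dimension at most one. This is Theorem~\ref{thm:galois}, and its proof occupies the last two sections.

Let $R$ be the mod $p$ deformation ring at the original level. In \S\ref{sec:finite} we show that $\dim R\leq 2$, by inducing to $\GSp_4$ and applying the finiteness theorem for polarized ordinary deformation rings. This follows the strategy of Allen and Calegari \cite{AC}.

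In \S\ref{sec:prime} we choose $q$. A single prime cannot kill a large dual Selmer group, so we aim for something weaker. Ramification at $q$ is measured by one element $x\in R_q$, and $R_q/(x)$ is a hypersurface in $R$, which we can arrange to have dimension at most one. A surface in $\Spec R_q$ would then be a family moving away from a curve $\p$ in $\Spec R$. The reciprocity law expresses the obstruction class of this family through the values of global cocycles at the Frobenius of $q$. On the other hand, for all but finitely many $\p$, the obstruction classes of such families lie in a proper subvariety of the obstruction space. This subvariety comes from a normal cone, as in the work of Behrend and Fantechi \cite{BF}. The values of the cocycles are Zariski dense, so we can avoid it. The idea of choosing auxiliary primes relative to a one-dimensional prime of characteristic $p$ goes back to Skinner and Wiles \cite{SW}.

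\section{Ordinary Cohomology and Galois Deformations}\label{sec:setup}

Throughout, $F$ is an imaginary quadratic field and $p\geq 11$ splits in $F$. Let $E/\QQ_p$ be a finite extension with ring of integers $\O$, uniformizer $\varpi$ and residue field $k$. We write $\Gamma_L$ for the absolute Galois group of a field $L$, $\Gamma_v$ for a decomposition group, and $\epsilon$ for the cyclotomic character. Its reduction $\epsbar:\Gamma_F\to\FF_p^\times$ is surjective.

\subsection{Hida Theory}

For a neat compact open subgroup $K'\subset\GL_2(\AA_F^\infty)$, let
\[
Y_{K'}=\GL_2(F)\backslash\bigl(\mathbf H^3\times\GL_2(\AA_F^\infty)\bigr)/K'.
\]
This is a finite union of oriented non-compact hyperbolic three-manifolds. Fix a tame level $K=\prod_{v\nmid p}K_v$ with $K_v\subset\GL_2(\O_{F_v})$, which is neat in the sense that $K\cdot\GL_2(\O_F\otimes\ZZ_p)$ is neat. Let $K(n)$ be the product of $K$ with the group of matrices in $\GL_2(\O_F\otimes\ZZ_p)$ that are upper triangular and unipotent modulo $p^n$. Fix a finite set $S$ of finite places of $F$, stable under complex conjugation, which contains the places above $p$, those ramified over $\QQ$, and those where $K_v$ is not maximal. Let $\Gamma_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$.

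The diagonal matrices congruent to $1$ modulo $p$ act on the tower $Y_{K(n)}$. Their completed group ring $\Lambda$ is a power series ring over $\O$ in four variables. By the \emph{Hecke operators} we mean $T_v$ and $S_v$ for $v\notin S$, together with $U_v$, $S_v$ and the diamond operators for $v\mid p$. Here $S_v$ is the action of a uniformizer in the center. They act on homology by duality.

Let $\m$ be a maximal ideal of the Hecke algebra with residue field $k$, such that $U_v\notin\m$ for $v\mid p$ and $H^*(Y_{K(1)},k)_\m\neq 0$. By Hida's independence of weight, this covers ordinary eigensystems of every weight and $p$-power level. Let $\rhobar:\Gamma_S\to\GL_2(k)$ be the associated representation \cite{Sch}. We assume from now on that \emph{the image of $\rhobar$ contains $\SL_2(\FF_p)$}, and that $k$ contains the eigenvalues of all its elements. Define
\[
H(K)=\varinjlim_n H^1(Y_{K(n)},E/\O)_\m,\qquad M(K)=\Hom_\O(H(K),E/\O).
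\]
For a prime $q\notin S$, let $K_0(q)\subset K$ be the subgroup that is upper triangular modulo $q$. We define $H(K_0(q))$ and $M(K_0(q))$ in the same way, omitting $T_q$. By the Chebotarev density theorem, omitting $T_q$ does not change $H(K)$.

\begin{fact}\label{fact:hida}
For $K'=K$ or $K_0(q)$, the $\Lambda$-module $M(K')$ is finitely generated and torsion. There are isomorphisms
\[
\Tor_i^\Lambda(M(K'),k)\simeq H_{i+1}(Y_{K'(1)},k)_\m\qquad(i\geq 0),
\]
compatible with the pullback and trace maps between tame levels. In particular $M(K')$ has projective dimension at most one, and $M(K)\neq 0$.
\end{fact}

This is Hida's theorem \cite{Hid}. In the language of \cite[\S6]{KT} and \cite[\S5.2]{ACC}, there is a perfect complex of $\Lambda$-modules which computes the localized homology of the tower, and whose specializations compute the ordinary homology in each weight. Modulo the maximal ideal of $\Lambda$ it has homology only in degrees $1$ and $2$, since $H_0$ is Eisenstein and $H_3=0$. So it is represented by a map between two free modules. This map is generically an isomorphism, because non-Eisenstein cohomology in characteristic zero is cuspidal and hence vanishes in non-parallel weight. It is therefore a free resolution of $M(K')$.

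\subsection{Galois Representations}

\begin{defn}
An element $\sigma\in\Gamma_S$ is a \emph{Ramakrishna element} if $\epsbar(\sigma)\neq\pm1$ and $\rhobar(\sigma)$ has eigenvalues $\epsbar(\sigma)\beta$ and $\beta$ for some $\beta\in k^\times$. A prime $q\notin S$ is a \emph{Ramakrishna prime} if its Frobenius elements are Ramakrishna elements.
\end{defn}

By Dickson's classification, the projective image of $\rhobar$ is $\PSL_2(k_0)$ or $\PGL_2(k_0)$ for some finite field $k_0$. The representation $\ad^0\rhobar$ is absolutely irreducible.

\begin{lem}\label{lem:image}
Ramakrishna elements exist. Furthermore, $\rhobar$ is decomposed generic: there is a prime $\ell\neq p$, split in $F$, such that at both places above $\ell$ the representation $\rhobar$ is unramified and the ratio of the Frobenius eigenvalues is not $\ell^{\pm1}$.
\end{lem}

\begin{proof}
Taking commutators and squares shows that the image of $\Gamma_S$ in $\PGL_2(k_0)\times\FF_p^\times$ contains $\PSL_2(k_0)\times(\FF_p^\times)^2$. If $b$ generates $\FF_p^\times$, a preimage of $(\operatorname{diag}(b,b^{-1}),b^2)$ is a Ramakrishna element.

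Let $F'$ be the normal closure over $\QQ$ of the field cut out by the projective representation. Then $\Gal(F'/F)$ has at most two abelian composition factors, each of order two, so $\zeta_p\notin F'$. Take a large $\ell\not\equiv1\pmod p$ that splits completely in $F'$.
\end{proof}

\begin{fact}\label{fact:lgc}
Let $q\notin S$ be a prime whose residue characteristic splits in $F$. Let $\TT\subset\End_\Lambda(M(K_0(q)))$ be the $\Lambda$-algebra generated by the Hecke operators and $U_q$, and let $A$ be a quotient of $\TT$ that is a domain. There is a continuous lift $\rho_A:\Gamma_{S\cup\{q\}}\to\GL_2(A)$ of $\rhobar$ with the following properties.
\begin{enumerate}
\item For $v\notin S\cup\{q\}$, a geometric Frobenius has characteristic polynomial $X^2-T_vX+Nv\,S_v$.
\item For $v\mid p$ and $g\in\Gamma_v$, the characteristic polynomial of $\rho_A(g)$ is $(X-\chi_{v,1}(g))(X-\chi_{v,2}(g))$. Here $\chi_{v,i}:\Gamma_v\to A^\times$ is a continuous character, and on inertia $\epsilon^{i-1}\chi_{v,i}$ corresponds under class field theory to the diamond operators in the $i$th diagonal entry.
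\item A lift of geometric Frobenius at $q$ has determinant $Nq\,S_q$, and $U_q$ is one of its eigenvalues.
\end{enumerate}
\end{fact}

This is \cite[Theorems 3.1.1 and 5.5.1]{ACC}, which apply by Lemma~\ref{lem:image}. Those theorems hold at each finite level modulo a nilpotent ideal of bounded exponent, so they hold for any domain quotient of $\TT$.

\begin{remark}
Theorem 5.5.1 of \cite{ACC} is stated for CM fields whose maximal totally real subfield is not $\QQ$. That hypothesis is there in order to use the vanishing theorem of Caraiani and Scholze, through \cite[Theorem 4.3.3]{ACC}. Koshikawa has since proved the vanishing theorem for every CM field \cite[Theorem 1.3]{Kos}, so the hypothesis can be dropped; see also \cite[\S2.1]{CN}.
\end{remark}

The next statement is needed only to lift individual cohomology classes, and not for Theorem~\ref{thm:main}.

\begin{fact}\label{fact:nonil}
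Let $W\subset H(K)$ be a non-zero finite Hecke-stable submodule, and let $\TT_W\subset\End(W)$ be the $\O$-algebra generated by the $T_v$ and $S_v$ for $v\notin S$. There is a lift $\rho_W:\Gamma_S\to\GL_2(\TT_W)$ of $\rhobar$ with the characteristic polynomials of Fact~\ref{fact:lgc}(1).
\end{fact}

This is the main theorem of \cite{CGH}, which removes the nilpotent ideal when $p$ splits completely. We apply it to $H^2(Y_{K(n)},\O)$, which is Poincar\'e dual to $H^1(Y_{K(n)},E/\O)$ away from the Eisenstein maximal ideals.

\subsection{Deformation Rings in Characteristic $p$}

A \emph{coefficient algebra} is a complete local Noetherian $k$-algebra with residue field $k$. All lifts of $\rhobar$ or its restrictions to a coefficient algebra will be required to have determinant $\delta:=\det\rhobar$.

For $v\in S$ prime to $p$, let $R_v$ be the universal lifting ring of $\rhobar|_{\Gamma_v}$. For $v\mid p$, let $R_v$ represent pairs $(\rho_v,\chi_v)$, where $\rho_v$ lifts $\rhobar|_{\Gamma_v}$, the character $\chi_v$ lifts the residual character $\overline\chi_{v,1}$ determined by $\m$, and
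\begin{equation}\label{eq:ord}
\tr\rho_v=\chi_v+\delta\chi_v^{-1}.
\end{equation}
Let $R_\loc$ be the completed tensor product of the $R_v$ for $v\in S$. Let $R$ represent deformations of $\rhobar$ to $\Gamma_S$ together with characters $\chi_v$ satisfying \eqref{eq:ord}, and fix a representative $\rho^u:\Gamma_S\to\GL_2(R)$ of the universal deformation. Adding a framing $\alpha_v$ at each $v\in S$ gives the ring
\[
R^\square=R[[w_1,\dots,w_{4s-1}]],\qquad s=\#S.
\]
It is an $R_\loc$-algebra by means of the lifts $\alpha_v^{-1}\rho^u|_{\Gamma_v}\alpha_v$.

\begin{lem}\label{lem:presentation}
We have $R^\square=P/J$, where $P=R_\loc[[z_1,\dots,z_g]]$ and $J=(f_1,\dots,f_m)$, with
\[
g-m=s-4\qquad\text{and}\qquad\dim P\leq m+4s.
\]
\end{lem}

\begin{proof}
The presentation is the base change to $R_\loc$ of the usual presentation of the framed deformation ring over the unrestricted local lifting rings \cite[\S4.1]{Kis}. The number of generators minus the number of relations is $(s-1)-3$, where the $3$ comes from the complex place.

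Since $p$ is odd, a lift with arbitrary determinant is uniquely the twist of a lift with determinant $\delta$ by a residually trivial character. For $v\nmid p$, the mod $p$ lifting ring with arbitrary determinant has dimension $4$ \cite[Theorem 2.5]{Sho}, so $\dim R_v=3$. For $v\mid p$, it has dimension $8$ and its absolutely irreducible locus is open and dense \cite[\S3]{BIP}. So the reducible locus with determinant $\delta$ has dimension at most $5$. As $\Spec R_v$ is finite over this locus, $\dim R_v\leq5$. Thus $\dim P\leq 3s+4+g=m+4s$.
\end{proof}

For a prime $\p$ of $R$, write $\rho_\p$ for $\rho^u$ modulo $\p$.

\begin{lem}\label{lem:dense}
If $\p$ is not maximal, the Zariski closure of the image under $\rho_\p$ of any open subgroup of $\Gamma_S$ contains $\SL_2$.
\end{lem}

\begin{proof}
The ring $R$ is topologically generated by the traces of $\rho^u$ and the values of the $\chi_v$. If $\rho_\p$ had finite image, these would be algebraic over $k$ in the domain $R/\p$, forcing $R/\p=k$. So the identity component of the Zariski closure of the image is a non-trivial subgroup of $\SL_2$. Its Lie algebra is a non-zero subrepresentation of $\ad^0\rho_\p$, which is absolutely irreducible.
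\end{proof}

\subsection{Ramakrishna's Condition}\label{sec:ram}

Let $q$ be a Ramakrishna prime. Choose an arithmetic Frobenius $\sigma_q\in\Gamma_q$ and a generator $\tau_q$ of tame inertia. A lift $\rho$ of $\rhobar|_{\Gamma_q}$ to a coefficient algebra $A$ is tame. Fix eigenvectors $\overline e_1,\overline e_2\in k^2$ of $\rhobar(\sigma_q)$ with eigenvalues $Nq\,\beta$ and $\beta$, and let $e_1,e_2\in A^2$ be their projections to the corresponding eigenlines of $\rho(\sigma_q)$. Let $N$ be the endomorphism with $Ne_2=e_1$ and $Ne_1=0$. Then
\begin{equation}\label{eq:tau}
\rho(\tau_q)=1+xN\qquad\text{for some }x\in\m_A.
\end{equation}
To see this, let $I$ be the ideal generated by the other three entries of $\rho(\tau_q)-1$ in the basis $e_1,e_2$. Since $Nq\not\equiv\pm1\pmod p$, the relation $\sigma_q\tau_q\sigma_q^{-1}=\tau_q^{Nq}$ gives $I=\m_AI$, so $I=0$.

\begin{defn}
Let $R_q$ represent deformations $\rho$ of $\rhobar$ to $\Gamma_{S\cup\{q\}}$, together with characters $\chi_v$ satisfying \eqref{eq:ord}, such that $\tr\rho(\sigma_q)=\tr\rhobar(\sigma_q)$.
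\end{defn}

The trace condition is the form taken in characteristic $p$ by the condition of \cite{Ram} that the eigenvalues of Frobenius have ratio $Nq$. For $\sigma\in\Gamma_S$, put
\[
y(\sigma)=\tr\rho^u(\sigma)-\tr\rhobar(\sigma)\in\m_R.
\]
By \eqref{eq:tau}, we have
\begin{equation}\label{eq:modx}
R_q/(x)=R/(y(\sigma_q)).
\end{equation}
The following theorem is our main result on the Galois side. We prove it in \S\ref{sec:finite} and \S\ref{sec:prime}.

\begin{thm}\label{thm:galois}
Let $\U\subset\Gamma_S$ be a non-empty open set of Ramakrishna elements. There is a non-empty open set $\U'\subset\U$ such that $\dim R_q\leq1$ for every prime $q\notin S$ with a Frobenius element in $\U'$.
\end{thm}

\section{Raising the Level}\label{sec:level}

In this section we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:galois}. The treatment of the degeneracy maps adapts \cite[Chapter 4]{CV} to Hida's tower.

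\subsection{The New Part}

Let $q\notin S$ have uniformizer $\pi_q$, and put $\eta=\left(\begin{smallmatrix}0&1\\ \pi_q&0\end{smallmatrix}\right)\in\GL_2(F_q)$. Let $d_1$ be the projection from level $K_0(q)$ to level $K$, and let $d_2$ be its composition with $\eta$. These give maps
\[
d^*=d_1^*+d_2^*:H(K)^2\to H(K_0(q)),\qquad d_*=(d_{1*},d_{2*}):H(K_0(q))\to H(K)^2,
\]
and the usual coset computations give
\begin{equation}\label{eq:matrix}
d_*d^*=\begin{pmatrix}Nq+1&T_q\\ S_q^{-1}T_q&Nq+1\end{pmatrix},\qquad d_1^*d_{1*}=1+U_q\eta^{-1},\qquad\eta^2=S_q.
\end{equation}

\begin{defn}
Let $H^\new$ be the kernel of $d_*$. Let $M^\new$ be its Pontryagin dual, which is a quotient of $M(K_0(q))$. Let $\TT^\new\subset\End_\Lambda(M^\new)$ be the $\Lambda$-algebra generated by the Hecke operators and $U_q$.
\end{defn}

The module $H^\new$ is stable under $\eta$, and \eqref{eq:matrix} shows that $U_q=-\eta$ on it. So $U_q$ does preserve it, and
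\begin{equation}\label{eq:Uq}
U_q^2=S_q\quad\text{in }\TT^\new.
\end{equation}
We need Ihara's lemma at level $K(1)$, and include the standard proof.

\begin{lem}\label{lem:ihara}
Let $\n$ be a maximal ideal of the algebra generated by the $T_v$ and $S_v$ for $v\notin S\cup\{q\}$, whose Galois representation is absolutely irreducible. Then
\[
d^*:H^1(Y_{K(1)},k)_\n^2\to H^1(Y_{K_0(q)(1)},k)_\n
\]
is injective.
\end{lem}

\begin{proof}
Suppose $d_1^*a+d_2^*b=0$. By the Mayer--Vietoris sequence, $(a,-b)$ comes from a class on the double mapping cylinder of $d_1$ and $d_2$. The group $G^0\subset\GL_2(F_q)$ of matrices with unit determinant acts on the Bruhat--Tits tree with an edge as fundamental domain. So the components of the cylinder have fundamental groups of the form
\[
\Delta=\GL_2(F)\cap h\,(G^0\times K(1)^q)\,h^{-1},\qquad h\in\GL_2(\AA_F^\infty).
\]
Each $\Delta\cap\SL_2(F)$ is a congruence subgroup commensurable with $\SL_2(\O_F[1/q])$. By \cite{Ser} its congruence kernel has order dividing the number of roots of unity in $F$, which is prime to $p$. Hence every homomorphism $\Delta\to k$ vanishes on a congruence subgroup.

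Thus $a$ and $b$ vanish on $Y_{K'}$ for some open normal subgroup $K'\subset K(1)$, so they come from $H^1(K(1)/K',H^0(Y_{K'},k))$. This is compatible with almost all $T_v$ and $S_v$. Every eigensystem in $H^0$ has a reducible Galois representation, so $a=b=0$.
\end{proof}

Put $y_q=S_q^{-1}T_q^2-(Nq+1)^2$, and define the \emph{$q$-stabilization} of $c\in H(K)$ to be
\[
c^{(q)}=(Nq+1)\,d_1^*c-d_2^*S_q^{-1}T_qc.
\]

\begin{prop}\label{prop:new}
Let $q$ be a Ramakrishna prime.
\begin{enumerate}
\item Stabilization embeds the $y_q$-torsion of $H(K)$ into $H^\new$. In particular $H^\new\neq0$.
\item Every associated prime of the $\Lambda$-module $M^\new$ has height one.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:ihara}, Fact~\ref{fact:hida} and Nakayama's lemma, the dual of $d^*$ is a surjection $M(K_0(q))\to M(K)^2$. So $d^*$ is injective on $H(K)^2$. Since $Nq+1$ is a unit, stabilization is injective. By \eqref{eq:matrix} we have $d_*c^{(q)}=(-y_qc,0)$. Finally $y_q\in\m$, so the $y_q$-torsion of $H(K)$ is non-zero. This proves (1).

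Let $t:M(K)^2\to M(K_0(q))$ be the dual of $d_*$, so that $M^\new$ is its cokernel. On $\Tor_1^\Lambda(-,k)$ it induces the transfer map on $H_2(-,k)_\m$. Poincar\'e duality identifies transfer on $H_2$ with pullback on $H^1_c$, and carries non-Eisenstein maximal ideals to non-Eisenstein maximal ideals. At such an ideal $H^1_c=H^1$ \cite[Theorem 4.2]{NT}. So Lemma~\ref{lem:ihara} shows that $t$ is injective on $\Tor_1$.

Choose minimal free resolutions $P_1\to P_0$ of $M(K)^2$ and $Q_1\to Q_0$ of $M(K_0(q))$, and lift $t$ to them. The map $P_1\to Q_1$ is injective modulo the maximal ideal, so it is split injective. The mapping cone is therefore quasi-isomorphic to a map of free modules
\[
(P_0\oplus Q_1)/P_1\to Q_0,
\]
with kernel $\ker t$ and cokernel $M^\new$. The kernel is both torsion and torsion-free, so it vanishes. Thus $M^\new$ is a torsion module of projective dimension at most one, and (2) follows from the Auslander--Buchsbaum formula.
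\end{proof}

\subsection{Producing Lifts}

We can now state the full result.

\begin{thm}\label{thm:precise}
Let $F$ be an imaginary quadratic field, $p\geq11$ a prime split in $F$, and $K$ a neat tame level. Let $\m$ be an ordinary maximal ideal as in \S\ref{sec:setup} for which the image of $\rhobar$ contains $\SL_2(\FF_p)$. Let $W\subset H(K)$ be any finite Hecke-stable submodule. Then for a set of primes $q$ of positive density:
\begin{enumerate}
\item $H^\new$ is non-zero and $p$-divisible, or equivalently $M^\new$ is non-zero and $p$-torsion free;
\item $\TT^\new$ is flat over $\O$, and each of its irreducible components has dimension four;
\item stabilization embeds $W$ in $H^\new$, compatibly with the Hecke operators away from $q$.
\end{enumerate}
\end{thm}

\begin{proof}
We first find a non-empty open set $\U$ of Ramakrishna elements such that $y_qW=0$ whenever $q$ has a Frobenius element in $\U$. If $W=0$, this is Lemma~\ref{lem:image}. Otherwise take any Ramakrishna element $\sigma$. After replacing it by a suitable $p$-power, which leaves $\rhobar(\sigma)$ and $\epsbar(\sigma)$ unchanged, we may assume that $(\rho_W(\sigma),\epsilon(\sigma))\in\GL_2(\TT_W)\times\TT_W^\times$ has order prime to $p$. Then $\epsilon(\sigma)$ and the ratio of the eigenvalues of $\rho_W(\sigma)$ are roots of unity of order prime to $p$ with the same reduction, so they are equal. Let $\U$ be the set of elements with the same image as $\sigma$ in this finite group. If $\sigma_q\in\U$, then
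\[
\frac{T_q^2}{Nq\,S_q}=\frac{(\tr\rho_W(\sigma_q))^2}{\det\rho_W(\sigma_q)}=\frac{(Nq+1)^2}{Nq}
\]
in $\TT_W$, so $y_qW=0$.

Let $\U'\subset\U$ be given by Theorem~\ref{thm:galois}. The primes $q$ that have a Frobenius element in $\U'$, and whose residue characteristic splits in $F$, contain a set of positive density. Fix such a $q$. Proposition~\ref{prop:new} gives (3) and shows that $H^\new\neq0$.

Let $A$ be a quotient of $\TT^\new/\varpi$ that is a domain. We claim that $\dim A\leq3$. Write $\det\rho_A=\delta\psi^2$, where $\psi$ takes values in $1+\m_A$, and consider $\rho_A\otimes\psi^{-1}$ with the characters $\chi_{v,1}\psi^{-1}$. It satisfies \eqref{eq:ord} by Fact~\ref{fact:lgc}(2). By Fact~\ref{fact:lgc}(3) and \eqref{eq:Uq}, the eigenvalues of $\sigma_q$ have ratio $Nq$. Their product also lies in $k$, so they equal their reductions. We obtain a homomorphism
\[
R_q\mathbin{\widehat\otimes}_kk[[X]]\to A,
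\]
where $X$ is the maximal abelian pro-$p$ quotient of $\Gamma_{S\cup\{q\}}$, acting through $\psi$. The image contains the values of all the $\chi_{v,i}$, and hence the image of $\Lambda$. So the homomorphism is finite. As $X$ has $\ZZ_p$-rank two and $\dim R_q\leq1$, the claim follows.

If $M^\new$ had $p$-torsion, it would have an associated prime containing $\varpi$. By Proposition~\ref{prop:new}(2) this prime would be $\varpi\Lambda$. Then $\TT^\new/\varpi$ would have dimension four, contradicting the claim. This proves (1). Finally $\TT^\new$ embeds in a finite direct sum of copies of $M^\new$. So it has no $p$-torsion, and its minimal primes lie over height one primes of $\Lambda$. This proves (2).
\end{proof}

Theorem~\ref{thm:main} follows, as $\TT^\new[1/p]$ is non-zero of dimension three.

\begin{remark}\label{rmk:completed}
Let $\widehat H=\Hom_\O(E/\O,H^\new)$. This is a torsion-free module of $p$-adically completed cohomology classes, and part (1) says that $\widehat H/p^n=H^\new[p^n]$ for every $n$. So for every $c\in W$, the class $c^{(q)}$ is the reduction of a class in $\widehat H$. Furthermore, for any point $\TT^\new\to\O'$ with values in the integers of a finite extension of $E$, the module $M^\new\otimes_{\TT^\new}\O'$ has positive rank. Hence $\widehat H\otimes_\O\O'$ contains an eigenclass with these eigenvalues. Since $H^0$ is Eisenstein, $\widehat H$ injects into the completed cohomology of tame level $K_0(q)$.
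\end{remark}

\section{The Dimension of the Ordinary Deformation Ring}\label{sec:finite}

We begin the proof of Theorem~\ref{thm:galois} with a bound that exceeds the expected dimension by one.

\begin{prop}\label{prop:finite}
We have $\dim R\leq2$.
\end{prop}

We use the following special cases of \cite[Theorems 3.1.2 and 2.4.2]{BLGGT}. The second is due to Geraghty and Thorne.

\begin{fact}\label{fact:potaut}
Let $L_0$ be totally real, and let $\rbar:\Gamma_{L_0}\to\GSp_4(\overline\FF_p)$ be continuous with multiplier $\epsbar^{-3}$. There is a finite totally real extension $L^+/L_0$, linearly disjoint from any given finite extension, over which $\rbar$ and its multiplier arise from an ordinary, regular algebraic, cuspidal, polarized automorphic representation of $\GL_4$.
\end{fact}

\begin{fact}\label{fact:thorne}
Let $p\geq11$, and let $L$ be a CM field with maximal totally real subfield $L^+$ and $\zeta_p\notin L$. Let $\Sigma$ be a finite set of places of $L^+$, split in $L$, containing those above $p$. Suppose $\rbar$ arises, with multiplier $\epsbar^{-3}$, from an ordinary, regular algebraic, cuspidal, polarized automorphic representation of $\GL_4(\AA_L)$ unramified outside $\Sigma$. Suppose that $\rbar|_{\Gamma_{L(\zeta_p)}}$ is irreducible.

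Consider polarized deformations of $\rbar$ with multiplier $\epsilon^{-3}$, unramified outside $\Sigma$. At a chosen place of $L$ over each $p$-adic place of $L^+$, require the lift to factor through the reduced $p$-torsion free quotient of the lifting ring whose $\overline\QQ_p$-points are the semistable ordinary representations with Hodge--Tate weights $\{0,1,2,3\}$. The resulting universal deformation ring is finite over $\ZZ_p$.
\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
The restrictions of the two characters $\chi_v$ to inertia make $R$ an algebra over a power series ring in two variables. Suppose $\dim R\geq3$. Then the fiber over the closed point contains a one-dimensional prime. Normalizing, and enlarging $k$, we get a lift $\rho:\Gamma_S\to\GL_2(k[[t]])$ satisfying \eqref{eq:ord} for which the $\chi_v$ have finite order on inertia. By Lemma~\ref{lem:dense} it has infinite image. We will show that its image is finite.

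We repeatedly use that a totally real field has totally real extensions with prescribed completions at finitely many finite places, linearly disjoint from a given finite extension \cite[Lemma 4.1.2]{CHT}. We also enlarge $k$ when needed.

\emph{Step 1: a symplectic representation.} The obstruction to taking a square root of the character $\delta\epsbar^3$ lies in the $2$-torsion of the Brauer group of $F$. Choose a totally real field $L_1$ such that $FL_1$ splits this class, with $L_1$ linearly disjoint from the normal closure of the field cut out by $\rhobar$ over $F(\zeta_p)$. There is then a character $\psi:\Gamma_{FL_1}\to k^\times$ with $\delta\psi^2=\epsbar^{-3}$.

Choose distinct conjugate places $u,u'$ of $FL_1$ over $L_1$, away from $S$, at which $\psi$ is unramified. Multiply $\psi$ by a quadratic character that is ramified at $u$ and not at $u'$. Define
\[
r=\Ind_{\Gamma_{FL_1}}^{\Gamma_{L_1}}(\rho\otimes\psi).
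\]
This is symplectic with multiplier $\epsbar^{-3}$. On $\Gamma_{FL_1(\zeta_p)}$, the two summands of $\rbar$ are absolutely irreducible, and they are not isomorphic because only one of them ramifies above $u$. Since $F\not\subset L_1(\zeta_p)$, the restriction of $\rbar$ to $\Gamma_{L_1(\zeta_p)}$ is absolutely irreducible.

\emph{Step 2: automorphy.} We take all further extensions to be linearly disjoint over $L_1$ from the field cut out by $\rbar$ and $\epsbar$. Since $p$ splits in $F$, at each $p$-adic place $r$ is a sum of two representations of rank two. By \eqref{eq:ord}, each has a stable line over $k((t))$ and hence over $k[[t]]$. Their diagonal characters have finite order on inertia. Choose a totally real $L_0/L_1$ whose $p$-adic completions contain $\zeta_p$ and make all these characters unramified.

Apply Fact~\ref{fact:potaut} to get $L^+$ and an automorphic representation $\Pi$. Let $\Sigma$ contain the $p$-adic places and those where $r$ or $\Pi$ ramifies, and choose a CM quadratic extension $L/L^+$ in which $\Sigma$ splits. The base change of $\Pi$ to $L$ satisfies the hypotheses of Fact~\ref{fact:thorne}. As the multiplier is totally odd, the symplectic form makes $r|_{\Gamma_L}$ a polarized deformation of $\rbar|_{\Gamma_L}$ \cite[\S1.1]{BLGGT}.

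\emph{Step 3: the condition at $p$.} Let $v$ be a $p$-adic place of $L$. Then $r|_{\Gamma_v}=r_1\oplus r_2$, where each $r_i$ is an unramified twist of an extension of the trivial character by an unramified character $\theta:\Gamma_v\to k[[t]]^\times$. Lift $\theta$ to an unramified character $\widetilde\theta$ with values in $\O[[t]]^\times$, taking $\widetilde\theta=1$ if $\theta=1$. By local duality,
\[
H^2\bigl(\Gamma_v,\O[[t]](\epsilon\widetilde\theta)\bigr)\simeq\O[[t]]/(\widetilde\theta(\mathrm{Frob}_v)-1),
\]
which has no $\varpi$-torsion. As $\epsbar$ is trivial on $\Gamma_v$, the map
\[
H^1\bigl(\Gamma_v,\O[[t]](\epsilon\widetilde\theta)\bigr)\to H^1\bigl(\Gamma_v,k[[t]](\theta)\bigr)
\]
is surjective. So $r_i$ lifts to an upper triangular representation $\widetilde r_i$ over $\O[[t]]$ whose diagonal characters on inertia are $\epsilon$ and $1$.

Now $\epsilon^{-1}\widetilde r_1\oplus\epsilon^{-3}\widetilde r_2$ lifts $r|_{\Gamma_v}$. It is upper triangular, with diagonal characters $1,\epsilon^{-1},\epsilon^{-2},\epsilon^{-3}$ on inertia. All of its $\overline\QQ_p$-specializations are therefore ordinary and semistable with weights $\{0,1,2,3\}$. They are Zariski dense in $\Spec\O[[t]]$, so this lift satisfies the local condition of Fact~\ref{fact:thorne}. Hence so does its reduction $r|_{\Gamma_v}$.

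Thus $r|_{\Gamma_L}$ is classified by a map from a finite $\ZZ_p$-algebra to $k[[t]]$. This map takes values in $k$. So $r$ has finite image, and therefore so does $\rho$.
\end{proof}

\section{Choosing the Auxiliary Prime}\label{sec:prime}

For a prime $\p$ of $R$ with $\dim R/\p=1$, we use the following notation. Let $B=R/\p$, and let $\kappa$ be its fraction field, a local field of characteristic $p$. Let $V=\ad^0\rho_\p$, a free $B$-module of rank three. Fix an identification $\mu_p\simeq\FF_p(\epsbar)$. Fix continuous cocycles
\[
\phi_1,\dots,\phi_d:\Gamma_S\to V(1)
\]
whose classes form a basis of $H^1(\Gamma_S,V(1))\otimes_B\kappa$. No local conditions are imposed on them.

\subsection{Obstructions and Reciprocity}

Let $A$ be a coefficient algebra, and let $A\to B'$ be a surjection onto a quotient $B'$ of $B$. Let $I$ be an ideal that is contained in, and killed by, the kernel of this surjection. Suppose we are given a lift $\rho_0:\Gamma_S\to\GL_2(A/I)$ of $\rho_\p\otimes_BB'$, and for each $v\in S$ a lift $\rho_v:\Gamma_v\to\GL_2(A)$ of $\rho_0|_{\Gamma_v}$. We recall the obstruction to finding a global lift with these restrictions.

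Choose a continuous set-theoretic lift $\widetilde\rho:\Gamma_S\to\GL_2(A)$ of $\rho_0$ with determinant $\delta$ and $\widetilde\rho(1)=1$. Write
\[
\widetilde\rho(g)\widetilde\rho(h)=(1+o(g,h))\widetilde\rho(gh),\qquad\rho_v=(1-c_v)\widetilde\rho|_{\Gamma_v}.
\]
Then $o$ is a $2$-cocycle with values in $V\otimes_BI$, and $dc_v=o|_{\Gamma_v}$. Let $\phi:\Gamma_S\to V(1)$ be a cocycle, and form cup products using the trace pairing. Suppose first that $A$ is finite. Since $H^3(\Gamma_S,I(1))=0$, we can write $o\cup\phi=de$, and we define
\[
\Ob(\phi)=\sum_{v\in S}\inv_v(c_v\cup\phi-e)\in I.
\]
For general $A$, we take the limit over finite quotients. This is the Poitou--Tate pairing of $\phi$ with the compactly supported class $(o,(c_v))$; see \cite[Chapter VIII]{NSW}. It does not depend on $\widetilde\rho$ or $e$, is unchanged when a $\rho_v$ is conjugated by a matrix congruent to $1$ modulo $I$, and is functorial in $(A,I)$.

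Let $q\notin S$. If $c$ is a cocycle on $\Gamma_q$ with values in a finite unramified $\FF_p$-representation and $\phi$ is an unramified cocycle with values in its Tate dual, then $\inv_q(c\cup\phi)=\langle c(\tau_q),\phi(\sigma_q)\rangle$ up to a factor in $\FF_p^\times$ depending only on $\tau_q$. We choose $\tau_q$ so that this factor is $1$.

\begin{lem}\label{lem:reciprocity}
Suppose that $A$ is finite and $I=xA$. Suppose that $\rho:\Gamma_{S\cup\{q\}}\to\GL_2(A)$ lifts $\rho_0$, restricts to $\rho_v$ for each $v\in S$, and satisfies $\rho(\tau_q)=1+xN$. Then
\[
\Ob(\phi)=x\cdot\tr(N\phi(\sigma_q)).
\]
\end{lem}

\begin{proof}
Write $\rho=(1-c)\widetilde\rho$. Then $c\cup\phi-e$ is a $2$-cocycle on $\Gamma_{S\cup\{q\}}$, so its local invariants sum to zero. Hence $\Ob(\phi)=-\inv_q(c\cup\phi-e)$.

Choose an unramified lift $(1-c')\widetilde\rho|_{\Gamma_q}$ of $\rho_0|_{\Gamma_q}$. The cocycle $c'\cup\phi-e$ is inflated from the unramified quotient of $\Gamma_q$, so it has invariant zero. Thus $\Ob(\phi)=\inv_q((c'-c)\cup\phi)$, and $(c'-c)(\tau_q)=xN$.
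\end{proof}

\subsection{The Cone of Obstructions}

\begin{defn}
A \emph{thickening at $\p$} consists of:
\begin{itemize}
\item a coefficient algebra $A$ and a non-zero-divisor $x\in\m_A$;
\item a surjection $R\to A/(x)$ whose kernel is contained in $\p$;
\item for each $v\in S$, a point $R_v\to A$ lifting the point of $R_v$ over $A/(x)$ given by $\rho^u|_{\Gamma_v}$ (and by $\chi_v$ when $v\mid p$).
\end{itemize}
\end{defn}

Given a thickening, let $\p_A$ be the kernel of $A\to B$. Apply the previous construction to the ring $A/x\p_A$ and the ideal $xA/x\p_A$, which is a free $B$-module generated by $x$. Writing $\Ob(\phi_j)=x\omega_j$, we call $\omega=(\omega_1,\dots,\omega_d)\in B^d$ the \emph{obstruction vector} of the thickening.

\begin{prop}\label{prop:cone}
For all but finitely many one-dimensional primes $\p$ of $R$, there is a proper Zariski closed subset $Z_\p\subset\AA^d_\kappa$ that contains the obstruction vector of every thickening at $\p$.
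\end{prop}

\begin{proof}
Write $R^\square=P/J$ as in Lemma~\ref{lem:presentation}.

\emph{Step 1: the cone.} For a prime $\mathfrak P\supset J$ of $P$, let $C(\mathfrak P)$ be the fiber at $\mathfrak P$ of the spectrum of the Rees algebra $\bigoplus_nJ^n$. This is the cone in $\AA^m$ cut out by the reductions of the homogeneous polynomials $\Phi$ over $P$ with $\Phi(f_1,\dots,f_m)=0$. Its dimension is the analytic spread of $JP_{\mathfrak P}$, which is at most $\dim P_{\mathfrak P}$. By upper semicontinuity of fiber dimension for projective morphisms, the set
\[
\Xi=\{\mathfrak P\in\Spec R^\square:\dim C(\mathfrak P)\geq m\}
\]
is closed. It has dimension at most $\dim P-m\leq4s$.

For each one-dimensional $\p$, the closed subset $\Spec B[[w_1,\dots,w_{4s-1}]]$ of $\Spec R^\square$ is irreducible of dimension $4s$. If it lies in $\Xi$, it is an irreducible component of $\Xi$. We exclude the finitely many $\p$ for which this happens.

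For any other $\p$, some non-zero power series over $B$ vanishes on the intersection with $\Xi$. It is non-zero at some point with coordinates in $\m_B$, since $\m_B$ is open in $\kappa$. Lifting the coordinates to $R$ gives an $R$-algebra map $R^\square\to R$ such that the kernel $\mathfrak P$ of
\[
\xi_0:P\to R^\square\to R\to B
\]
is not in $\Xi$. So $C:=C(\mathfrak P)\subset\AA^m_\kappa$ has dimension at most $m-1$.

\emph{Step 2: the Jacobian.} Let $D\subset\kappa^m$ be the image of the matrix $\mathcal J=\bigl(\xi_0(\partial f_i/\partial z_j)\bigr)$. We claim that
\begin{equation}\label{eq:rank}
\dim D\geq m-d.
\end{equation}
Let $\O_\kappa$ be the valuation ring of $\kappa$, with uniformizer $\pi$. Put $V_n=V\otimes_B\O_\kappa/\pi^n$, and measure lengths over $\O_\kappa$. The kernel of $\mathcal J$ on $(\O_\kappa/\pi^n)^g$ has length at least $n(g-\dim D)$. It is the module of $R_\loc$-derivations $R^\square\to\O_\kappa/\pi^n$.

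Such a derivation amounts to a cocycle $c:\Gamma_S\to V_n$ together with matrices $a_v\in M_2(\O_\kappa/\pi^n)$ such that $c|_{\Gamma_v}=da_v$ for $v\in S$, modulo the global coboundaries. The length of the module of derivations is therefore
\[
\operatorname{length}\ker\Bigl(H^1(\Gamma_S,V_n)\to\bigoplus_{v\in S}H^1(\Gamma_v,V_n)\Bigr)+\sum_{v\in S}\operatorname{length}H^0(\Gamma_v,V_n)+(s-1)n.
\]
The Tate dual of $V_n$ is $V_n(1)$, and neither has global invariants. By the Greenberg--Wiles formula, in which the complex place contributes $-3n$, this length equals
\[
\operatorname{length}H^1(\Gamma_S,V_n(1))+(s-4)n.
\]
The cohomology groups of $V(1)\otimes_B\O_\kappa$ are finitely generated, so the first term is $dn+O(1)$. Letting $n$ grow gives $g-\dim D\leq d+s-4=d+g-m$, which is \eqref{eq:rank}.

\emph{Step 3: the universal obstruction.} Lift the framings $\alpha_v$ to $P$. Conjugating the universal local lifts over $R_\loc$ by these matrices gives lifts of the $\rho^u|_{\Gamma_v}$ to $P$. So we can form the obstruction for the ring $P/\mathfrak PJ$ and the ideal $J/\mathfrak PJ$. Choose $\lambda_{ji}\in B$ with
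\[
\Ob(\phi_j)=\sum_i\lambda_{ji}f_i\quad\text{in }J/\mathfrak PJ,
\]
and let $\lambda:\AA^m_\kappa\to\AA^d_\kappa$ be the linear map with this matrix.

Let $C'\subset C$ be the closed set of points $c$ such that $c+D\subset C$ and $\lambda$ is constant on $c+D$. Let $Z_\p$ be the Zariski closure of $\lambda(C')$. Either $C'$ is empty, or it is stable under translation by $D$ and $\lambda$ factors through $C'/D$. In the second case, \eqref{eq:rank} gives
\[
\dim Z_\p\leq(m-1)-\dim D\leq d-1.
\]
In both cases $Z_\p$ is a proper closed subset.

\emph{Step 4: thickenings.} Consider a thickening at $\p$. The map $R^\square\to R$ of Step 1 gives a map $P\to A/(x)$. We lift it to $\xi:P\to A$ as follows. On $R_\loc$, use the given local lifts, conjugated by lifts of the framings. Send the $z_j$ to any lifts of their images. We have $\xi(f_i)=xb_i$ for unique $b_i\in A$. Let $\overline b\in B^m$ be the reduction of $(b_i)$ modulo $\p_A$.

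The map $\xi$ carries $J$ into $xA$ and $\mathfrak P$ into $\p_A$. It carries the local lifts of Step 3 to those of the thickening, up to conjugation by matrices congruent to $1$ modulo $x$. Functoriality of the obstruction gives $\omega=\lambda(\overline b)$.

If $\Phi$ is homogeneous of degree $n$ and $\Phi(f)=0$, then $x^n\,\xi(\Phi)(b)=0$. As $x$ is not a zero-divisor, $\xi(\Phi)(b)=0$. So $\overline b\in C$.

Finally, replacing $\xi(z_j)$ by $\xi(z_j)+xa_j$ for $a\in A^g$ replaces $\overline b$ by $\overline b+\mathcal J\overline a$, and does not change $\omega$. The set $\overline b+\mathcal JB^g$ is Zariski dense in $\overline b+D$. Hence $\overline b\in C'$ and $\omega\in Z_\p$.
\end{proof}

\subsection{Values of Cocycles}

Let $\Gamma'\subset\Gamma_S$ be the intersection of the kernels of $\rho^u$ and $\epsbar$. On $\Gamma'$, the cocycles $\phi_j$ are homomorphisms. In characteristic $p$, a subgroup that spans a vector space need not be Zariski dense, so the next lemma requires more than linear independence.

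\begin{lem}\label{lem:values}
The image of any open subgroup of $\Gamma'$ under $(\phi_1,\dots,\phi_d)$ is Zariski dense in $(V(1)\otimes_B\kappa)^d$.
\end{lem}

\begin{proof}
Since a vector space is irreducible, it suffices to treat $\Gamma'$ itself. Let $\Omega$ be its image, a compact $\Gamma_S$-stable subgroup.

The projective image of $\rho^u$ is an extension of $\PSL_2(k_0)$ or $\PGL_2(k_0)$ by a pro-$p$ group, so $\epsbar$ does not factor through it. Choose $\gamma$ with $\rho^u(\gamma)$ scalar and $\epsbar(\gamma)\neq1$. It is central in $\Gamma_S/\Gamma'$ and acts on $V(1)$ by the scalar $\epsbar(\gamma)$, so $H^1(\Gamma_S/\Gamma',V(1))=0$. Hence the restrictions of the $\phi_j$ to $\Gamma'$ are linearly independent over $\kappa$. As $V(1)\otimes\kappa$ is absolutely irreducible, it follows that $\Omega$ spans $(V(1)\otimes\kappa)^d$.

Let $\mathcal A\subset\End_B(V(1))$ be the closed subring generated by $\Gamma_S$. It preserves $\Omega$, and it is infinite by Lemma~\ref{lem:dense}. Its reduction modulo $\m_B$ is a finite ring that spans $M_3(k)$, so it is isomorphic to $M_3(k_1)$ for a subfield $k_1\subset k$. The kernel of reduction is topologically nilpotent, so matrix units lift to $\mathcal A$. Thus $\mathcal A\simeq M_3(B_1)$, where $B_1$ is the centralizer in $\mathcal A$ of the matrix units. The ring $B_1$ is infinite and consists of scalars. So $\Omega$ contains the $B_1$-span of a basis, which is Zariski dense.
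\end{proof}

\subsection{Proof of Theorem~\ref{thm:galois}}

Shrink $\U$ so that $\rhobar$ and $\epsbar$ are constant on it. For $\sigma\in\U$, let $N_\sigma\in M_2(R)$ be the nilpotent matrix attached to $\rho^u(\sigma)$ as in \S\ref{sec:ram}, using fixed residual eigenvectors. It depends continuously on $\sigma$. We first construct a good element $\sigma\in\U$, and then show that all nearby Frobenius elements work.

\emph{Step 1: choosing $\rho^u(\sigma)$.} Let $\mathcal E$ be the finite set consisting of the two-dimensional primes of $R$ and the one-dimensional primes excluded in Proposition~\ref{prop:cone}. It is finite by Proposition~\ref{prop:finite}. For $\p\in\mathcal E$, the closed set $\{\sigma\in\U:y(\sigma)\in\p\}$ has empty interior. Otherwise Lemma~\ref{lem:dense} would make the trace constant on a coset of $\SL_2$ in $\GL_2$.

So we may choose $\sigma_0\in\U$ such that $y(\sigma_0)$ lies in no member of $\mathcal E$. Then $\dim R/(y(\sigma_0))\leq1$. The set $\mathcal P$ of one-dimensional primes containing $y(\sigma_0)$ is finite, and $Z_\p$ is defined for each $\p\in\mathcal P$.

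\emph{Step 2: choosing the values of the cocycles.} For $\p\in\mathcal P$ and $\sigma\in\U$, put
\[
\omega_\p(\sigma)=\bigl(\tr(N_\sigma\phi_j(\sigma))\bigr)_{1\leq j\leq d}\in B^d.
\]
For $h\in\Gamma'$ we have $y(h\sigma_0)=y(\sigma_0)$, $N_{h\sigma_0}=N_{\sigma_0}$ and $\phi_j(h\sigma_0)=\phi_j(h)+\phi_j(\sigma_0)$. Pairing with $N_{\sigma_0}$ is a non-zero linear form on $V\otimes\kappa$. So by Lemma~\ref{lem:values}, the set of $h$ near $1$ with $\omega_\p(h\sigma_0)\in Z_\p$ is closed with empty interior in $\Gamma'$. We may therefore choose $\sigma=h\sigma_0\in\U$ with
\begin{equation}\label{eq:avoid}
\omega_\p(\sigma)\notin Z_\p\qquad\text{for all }\p\in\mathcal P.
\end{equation}

\emph{Step 3: a limit of deformation rings.} We claim that some neighborhood $\U'$ of $\sigma$ has the required property. If not, there are primes $q_n$ with $\dim R_{q_n}\geq2$, and choices of Frobenius elements whose images $\sigma_n\in\U$ converge to $\sigma$. By \eqref{eq:modx} we may choose a universal lift $\rho_n$ over $A_n:=R_{q_n}$ that agrees with $\rho^u$ modulo the element $x_n$ of \eqref{eq:tau}. So for each $n$ we have the following data:
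\[
A_n,\qquad x_n\in A_n,\qquad R\twoheadrightarrow A_n/(x_n),\qquad(R_v\to A_n)_{v\in S},
\]
where the last maps are given by the restrictions of $\rho_n$ and the characters $\chi_v$.

The embedding dimension of $A_n$ exceeds that of $R$ by at most one. So for each $j$, these data taken modulo $\m_{A_n}^j$ fall into finitely many isomorphism classes. By a diagonal argument, we obtain a coefficient algebra $A_\infty$ with data of the same kind, such that for each $j$ they agree modulo the $j$th power of the maximal ideal with the data of $A_n$ for infinitely many $n$. Write $x\in A_\infty$ for the limit of the $x_n$.

Since $\dim A_n\geq2$, we have $\dim_k\m_{A_n}^j/\m_{A_n}^{j+1}\geq j+1$ for every $j$. The same then holds for $A_\infty$, so $\dim A_\infty\geq2$. As $y(\sigma_n)$ converges to $y(\sigma)$, the ring $A_\infty/(x)$ is a quotient of $R/(y(\sigma))$, and so has dimension at most one.

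Let $A$ be a quotient of $A_\infty$ that is a domain of dimension at least two. Then $x\neq0$ in $A$, and $A/(x)$ has dimension one. Hence the kernel of $R\to A/(x)$ is contained in some $\p\in\mathcal P$, and $A$ is a thickening at $\p$. Its obstruction vector $\omega$ lies in $Z_\p$ by Proposition~\ref{prop:cone}.

\emph{Step 4: computing the obstruction.} Consider the finite ring $A^{(j)}=A/(x\p_A+\m_A^j)$. The ideal $xA^{(j)}$ is isomorphic to $B/\mathfrak b_j$ for an open ideal $\mathfrak b_j$, and $\bigcap_j\mathfrak b_j=0$ by Krull's intersection theorem. For infinitely many $n$, the ring $A^{(j)}$ is a quotient of $A_n$, compatibly with all the data. The image of $\rho_n$ is then a lift to which Lemma~\ref{lem:reciprocity} applies, and we get
\[
\omega\equiv\omega_\p(\sigma_n)\pmod{\mathfrak b_j}.
\]
For large $n$, the right side is congruent to $\omega_\p(\sigma)$ by continuity. As $j$ is arbitrary, $\omega_\p(\sigma)=\omega\in Z_\p$. This contradicts \eqref{eq:avoid}, and completes the proof of Theorem~\ref{thm:galois}. \qed

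\end{document}
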